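\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\JR}{J_{\mathbb{R}}}

\begin{document}

\title[Fibonacci maps of real critical order]{Universality for Fibonacci maps of real critical order\\ \tiny{with applications to the onset of wild attractors}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider Fibonacci maps of the interval with a critical point of real order $d$. We prove that for every $2<d\leq 6$ their renormalizations converge exponentially fast to a single limit, which depends analytically on $d$. The argument is not perturbative and uses no complex branched covering. As an application, the measure of the real Julia set and the existence of a wild attractor are governed by the sign of one analytic function of $d$. Together with a computer-assisted result of Dudko and Gaidashev, this gives a critical order at which the real Julia set of every Fibonacci map has Hausdorff dimension one and Lebesgue measure zero.
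\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Universality and the order of the critical point}
The small-scale geometry of an infinitely renormalizable map is expected to depend only on its combinatorics and on the order $d$ of its critical point. This statement makes sense for any real $d$. The classical proofs, due to Sullivan \cite{su}, McMullen \cite{mc} and Lyubich \cite{ly2}, extend the map to a holomorphic branched covering, so they need $d$ to be an even integer. The same is true of the theorem of Smania \cite{sm} on the convergence of the Fibonacci renormalization (see also Buff \cite{bu}).

For other orders, periodic points of the classical renormalization were constructed by Epstein \cite{ep} and Martens \cite{ma}. Their stability has been studied by perturbation: for $d$ close to $1$ by Collet, Eckmann and Lanford \cite{cel}, and for $d$ close to an even integer by Cruz and Smania \cite{cs} and by Gorbovickis and Yampolsky \cite{gy}.

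Here we prove global universality for Fibonacci maps of every real order $2<d\leq6$ (Theorem \ref{univ}). The lower end of this range is sharp, since for $d=2$ the geometry degenerates and depends on the map \cite{lm}. The upper end is a limitation of our estimates, and we do not treat $d>6$.

We work with the inverse branches of the renormalizations, which in the limit are Herglotz functions. The use of their integral representation to get a priori bounds goes back to Epstein \cite{ep}. The scaling factors satisfy $\lambda_{n+2}^d\asymp\lambda_n\lambda_{n+1}$, as in \cite{lm} and \cite{kn}, and this relation contracts when $d>2$. The difficulty is that the implied factor depends on the shapes of the branches, and these depend on all the previous scaling factors. We show that the limit branches are convex. We then isolate the first-order response of a shape to the last change of scale. It partly cancels with the direct terms, and what remains is too small to destroy the contraction.

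\subsection{Applications to wild attractors}
Quadratic Fibonacci maps have no wild attractor \cite{lm}\cite{ly1}, while Fibonacci maps of large order do have one \cite{bkns}. For each even $d\geq4$, Moreira and Smania \cite{ms} proved that all Fibonacci maps of order $d$ belong to the same one of three classes. The real Julia set has dimension smaller than one, or has dimension one and measure zero, or has positive measure. The class is given by the sign of the mean drift of a random walk.

The second class is the real analogue of the balanced case of Avila and Lyubich \cite{al}. It requires the drift to vanish, and there is no reason to expect this at an integer. To see the transition one has to let $d$ vary continuously. Bruin and Todd \cite{bt} did so in a piecewise linear model. Dudko and Gaidashev \cite{dg} constructed, with the help of a computer, renormalization cycles of orders $3.8$ and $5.1$, and showed that only the second has a wild attractor. So a transition takes place inside our range.

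We extend the trichotomy to all real $2<d\leq6$ and prove that the drift is analytic in $d$ (Theorem \ref{metric}). It follows that the second class does occur (Theorem \ref{critical}). Only this last theorem depends on \cite{dg}. All the other numerical inequalities in this article can be checked with a pocket calculator.

\section{Fibonacci maps and towers}

Fix a real number $d>2$ and denote
$$\rho:=1/d,\qquad \kappa:=1-\rho,\qquad \gamma:=d/2-1.$$
As in \cite[Section 8.2]{ms}, let $\F_d$ be the class of maps $f\colon I^0\sqcup I^1\to I$ with negative Schwarzian derivative which are infinitely renormalizable in the Fibonacci sense. Here $f\colon I^1\to I$ is a real analytic diffeomorphism, and on the symmetric interval $I^0$ we have $f(x)=\phi(|x|^d)$, where $\phi$ is a real analytic diffeomorphism. The {\bf real Julia set} $\JR(f)$ is the maximal invariant set of $f$. Let $\F_d^{uni}$ be the class of unimodal Fibonacci maps of the form $\phi(|x|^d)$ with negative Schwarzian derivative. Their first return maps belong to $\F_d$, and $\F_d^{uni}$ contains a map $|x|^d+c$.

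Given $\Lambda\in(0,1)$, denote $\mathbb{C}_\Lambda:=(\mathbb{C}\setminus\mathbb{R})\cup(-\Lambda^{-1},\Lambda^{-2})$. The {\bf Epstein class} $\E_\Lambda$ consists of the real-symmetric holomorphic functions $w$ on $\mathbb{C}_\Lambda$ which map the upper half-plane into the lower one and satisfy $w(0)=1$, $w(1)=0$. This class is compact.

Let $S_n$ be the Fibonacci numbers, $f_n:=f^{S_n}$ and $c_n:=f_n(0)$. We need the following known facts.

\begin{prop}[\cite{lm}, \cite{bkns}, \cite{su}]\label{known}
Let $f\in\F_d$. For large $n$ the following holds.
\begin{itemize}
\item[i.] $c_nc_{n+2}<0$ and $|c_{n+1}|<|f^{S_n+S_{n+2}}(0)|<|c_n|$.
\item[ii.] There is a diffeomorphism $U_n$, defined on the interval between $c_{n-2}$ and $c_{n-4}$, such that $U_n(f_n(x))=|x|^d$ for $|x|\leq|c_{n+1}|$.
\item[iii.] $\limsup|c_{n+2}/c_n|<1$.
\item[iv.] If $\limsup|c_{n+2}/c_n|<\Lambda<1$, then on each compact subset of $\mathbb{C}_\Lambda$ the functions
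$$w_n(z):=U_n(c_nz)/U_n(0)$$
are eventually holomorphic and uniformly bounded. All their limits belong to $\E_\Lambda$.
\end{itemize}
\end{prop}

The last item is Sullivan's convergence to the Epstein class (see \cite[Chapter VI]{dmvs}). It uses neither the parity of $d$ nor the sign of the Schwarzian derivative. Indeed $U_n$ is a composition of roots $x^\rho$, which preserve the half-planes, with analytic diffeomorphisms acting on small intervals of bounded total length.

Define the {\bf scaling factors} $\lambda_n:=|c_{n+1}/c_n|$ and $\mu_n:=\lambda_n\lambda_{n+1}$. The identity $f_{n+2}=f_n\circ f_{n+1}$ gives
\begin{equation}\label{rec}
w_{n+2}(z)=\frac{w_{n+1}(y_n(z))}{w_{n+1}(y_n(0))},\qquad y_n(z):=\Big(\frac{w_n(-\mu_nz)}{w_n(-\mu_n)}\Big)^{\rho}.
\end{equation}
Since $U_n(c_{n+2})=|c_{n+1}|^d$, we also have
\begin{equation}\label{closing}
\lambda_{n+2}^d=\frac{w_{n+1}(Y_n)}{w_{n+1}(-\mu_{n+1})},\qquad Y_n:=y_n(-\mu_{n+2})\geq\lambda_{n+1}.
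\end{equation}
The last inequality is item i., because $Y_n|c_{n+1}|=|f^{S_{n+1}+S_{n+3}}(0)|$.

A {\bf tower} of order $d$ is a sequence $(\lambda_n,w_n)_{n\in\mathbb{Z}}$ satisfying Eq. (\ref{rec}) and Eq. (\ref{closing}), such that $\lambda_n\leq1$, $\inf\lambda_n>0$, $\Lambda:=\sup\mu_n<1$ and $w_n\in\E_\Lambda$.

\begin{lem}\label{limit}
For $f\in\F_d$, every sequence of shifts $(\lambda_{n+N_j},w_{n+N_j})_n$ with $N_j\to\infty$ has a subsequence converging to a tower.
\end{lem}
\begin{proof}
By Proposition \ref{known} we only need to show that $\inf\lambda_n>0$. By compactness $1-Y_n\asymp\mu_n$. So $d\log\lambda_{n+2}=\log\lambda_n+\log\lambda_{n+1}+O(1)$, and $\log\lambda_n$ is bounded because $d>2$.
\end{proof}

\section{Statements of results}

\subsection{Universality}

\begin{thm}[Universality]\label{univ}
Let $2<d\leq6$. There is exactly one tower of order $d$. It is a constant sequence $(\lambda^\star,w^\star)$, and it depends real analytically on $d$. For every $f\in\F_d$,
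$$\lambda_n\to\lambda^\star\qquad\text{and}\qquad w_n\to w^\star$$
exponentially fast, uniformly on compact subsets of $\mathbb{C}_{(\lambda^\star)^2}$.
\end{thm}

By Proposition \ref{known}.ii, these data determine the rescaled maps $f_n$ up to sign. So the Fibonacci renormalizations of $f$ converge exponentially fast to a universal cycle.

\subsection{Applications to wild attractors}
Denote by $m$ the Lebesgue measure and by $HD$ the Hausdorff dimension.

\begin{thm}[Metric universality for real orders]\label{metric}
There is a real analytic function $M\colon(2,6]\to\mathbb{R}$ with the following properties.
\begin{itemize}
\item[-] If $M(d)<0$ then $HD(\JR(f))<1$ for all $f\in\F_d$.
\item[-] If $M(d)=0$ then $HD(\JR(f))=1$ and $m(\JR(f))=0$ for all $f\in\F_d$.
\item[-] If $M(d)>0$ then every $f\in\F_d$ has a wild attractor, and any two maps in $\F_d^{uni}$ are conjugate by an absolutely continuous homeomorphism.
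\end{itemize}
\end{thm}

\begin{thm}[The critical order]\label{critical}
There exists $d_\ast\in[3.8,5.1)$ such that
$$HD(\JR(f))=1\quad\text{and}\quad m(\JR(f))=0\qquad\text{for all } f\in\F_{d_\ast},$$
while every Fibonacci map of order $d_\ast<d\leq5.1$ has a wild attractor.
\end{thm}

\begin{rem}{\rm
It follows that the zeros of $M$ are isolated. We expect that there is only one, but we do not prove it.}
\end{rem}

\section{Preliminaries}

For a decreasing function $w$ with $w(0)=1$ and $w(1)=0$, denote
$$p:=-w'/w,\qquad \nu:=-w''/w'.$$
The {\bf nonlinearity} $\nu$ determines $w$ and $p$. We write $p_n,\nu_n$ for the functions associated to $w_n$, and similarly for other decorations.

\subsection{Bounds in the Epstein class}

\begin{lem}\label{herg}
If $w\in\E_\Lambda$ then $\nu$ is non-increasing, and for $|z|<1$
\begin{gather}
-\frac{2\Lambda^2}{1-\Lambda^2z}\leq\nu\leq\frac{2\Lambda}{1+\Lambda z},\label{koebe}\\
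\frac1{1-z}-\frac{\Lambda^2}{1-\Lambda^2z}\leq p\leq\frac1{1-z}+\frac{\Lambda}{1+\Lambda z},\label{p0}\\
\frac1{(1-z)^2}-\frac{\Lambda^4}{(1-\Lambda^2z)^2}-\frac{\Lambda^2}{(1+\Lambda z)^2}\leq p'\leq\frac1{(1-z)^2},\label{p1}\\
-\frac{2\Lambda^2}{(1+\Lambda z)^3}\leq(zp)''\leq\frac2{(1-z)^3}.\label{p2}
\end{gather}
\end{lem}
\begin{proof}
The Herglotz representation of $-w$ gives Eq. (\ref{koebe}) and $Sw\geq0$. Hence $\nu'=-Sw-\nu^2/2\leq0$. The Herglotz function $-\log w$ has imaginary part in $[0,\pi]$, so
$$p(z)=\int\frac{\varrho(t)\,dt}{(t-z)^2},\qquad0\leq\varrho\leq1,$$
with $\varrho=0$ on $(-\Lambda^{-1},1)$ and $\varrho=1$ on $(1,\Lambda^{-2})$. The kernels for $p$, $p'$ and $(zp)''$ have constant sign on each of the half-lines $t\leq-\Lambda^{-1}$ and $t\geq1$. Taking the extreme values of $\varrho$ we get the other inequalities.
\end{proof}

\subsection{The nonlinearity}
We have $p'=p(p-\nu)$ and
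\begin{equation}\label{pnu}
\frac1{p(z)}=\int_z^1\exp\Big(-\int_z^t\nu\Big)\,dt.
\end{equation}
So $p$ increases with $\nu$, and its derivative in the direction of a variation $v$ of $\nu$ is
\begin{equation}\label{pdot}
\dot p(z)=p(z)\int_z^1v(t)\frac{w(t)}{w(z)}\,dt.
\end{equation}
If $\nu$ is non-increasing, comparison with the constant $\nu(z)$ gives
\begin{equation}\label{pconst}
p\leq\frac{\nu}{1-e^{-(1-z)\nu}}\leq\frac1{1-z}+\nu^+.
\end{equation}
Suppose that $-\eta\leq\nu\leq a\Lambda/(1+\Lambda z)$, with $\eta\geq0$ and $0\leq a\leq1$. Then Eq. (\ref{pnu}) gives
\begin{equation}\label{pa}
\frac1{1-z}-\frac\eta2\leq p\leq\frac1{1-z}+\frac{a\Lambda}{2(1+\Lambda z)}.
\end{equation}
For the upper bound, apply Jensen's inequality to $(1+\Lambda t)^{-a}$ and use $(1+s)^a\leq1+as$.

Finally, differentiating Eq. (\ref{rec}) we get $\nu_{n+2}=\N(\mu_n,\nu_n,\nu_{n+1})$, where
\begin{equation}\label{N}
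\N(\mu,\nu,\nu^\circ)(z):=\mu\,\big(k(x)p(x)-\nu(x)\big),\qquad x=-\mu z,
\end{equation}
and
$$k(x):=\kappa+\rho\,y\,\nu^\circ(y),\qquad y=e^{-\rho\Phi(x)},\qquad\Phi(x):=\int_{-\mu}^xp.$$
Note that if $\mu\leq\Lambda$ and $z\in[-\Lambda,1]$, then $x\in[-\Lambda,\Lambda^2]$ and $y\in(0,1]$.

\section{A priori bounds}

From now on $2<d\leq6$.

\begin{lem}\label{half}
Every tower satisfies $\sup\mu_n\leq1/2$.
\end{lem}
\begin{proof}
Let $\Lambda=\sup\mu_n$, $q=1-\Lambda+\Lambda^2$ and $K(z)=(1-z)/(1-\Lambda^2z)$. By Eq. (\ref{p0}), the function $w_n/K$ is non-increasing and
$$Y_n^d=\frac{w_n(\mu_n\mu_{n+2})}{w_n(-\mu_n)}\geq\beta:=\frac{(1-\Lambda)^2}{q}.$$
Since $Y_n\geq\lambda_{n+1}\geq\mu_{n+1}\mu_{n+3}$, Eq. (\ref{closing}) gives
$$\lambda_{n+2}^d=Y_{n+1}^d\frac{w_{n+1}(Y_n)}{w_{n+1}(\mu_{n+1}\mu_{n+3})}\leq Y_{n+1}^d\min\{1,(1+\Lambda^2)K(\beta^\rho)\},$$
and also $\lambda_{n+3}^d\leq K(Y_{n+1})/K(-\mu_{n+2})$. Multiply these inequalities and let $\mu_{n+2}\to\Lambda$. We find $Y\in[\Lambda,1]$ such that
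\begin{equation}\label{crude}
\Lambda^d\leq q\,Y^dK(Y)\min\{1,(1+\Lambda^2)K(\beta^\rho)\}.
\end{equation}

In particular $\Lambda^6\leq qY^6K(Y)$. If $\Lambda\geq0.9$, the logarithmic derivative of $Y^6K(Y)$ on $[\Lambda,1)$ is at most $6/\Lambda-(1+\Lambda)/(1-\Lambda^3)<0$. This gives $1\leq qK(\Lambda)$, which is false. Since $Y^6(1-Y)\leq0.0567$, we also have $\Lambda^6(1-\Lambda^2)/q\leq0.0567$. The left side is log-concave in $\Lambda$ and exceeds $0.06$ at $2/3$ and at $0.9$. So $\Lambda<2/3$.

Now let $s=6/d\in[1,3)$. We have $Y^d(1-Y)\leq0.0567s$ and, by concavity, $K(\beta^\rho)\leq sK(\beta^{1/6})$. So Eq. (\ref{crude}) gives $\Lambda^6\leq(s^2b)^s$, where
$$b=b(\Lambda):=0.0567\,q\,\frac{1+\Lambda^2}{1-\Lambda^2}\,K(\beta^{1/6}).$$
Since $s\log(s^2b)$ is convex in $s$, we obtain $\Lambda\leq\max\{b^{1/6},3b^{1/2}\}$. The function $b$ is increasing on $[1/2,1)$. If $\Lambda>1/2$, we can therefore improve the bound $2/3$ successively to
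$$0.65,\quad0.611,\quad0.562,\quad0.531,\quad0.514,\quad0.504,\quad0.499,$$
which is a contradiction.
\end{proof}

\begin{lem}\label{shape}
Consider a tower, and let $\sup\mu_n\leq\Lambda\leq1/2$. On $[-\Lambda,1]$ we have
$$-0.1\leq\nu_n\leq\frac{\Lambda}{1+\Lambda z}.$$
If moreover $\Lambda\leq\min\{0.466,(3-\rho)/(6-\rho)\}$, then for every $\mu\in(0,\Lambda]$
$$0\leq\N(\mu,\nu_n,\nu_{n+1})\leq\frac{0.88\Lambda}{1+\Lambda z}.$$
\end{lem}
\begin{proof}
Let $\eta=\sup_n(-\nu_n(1))^+$, so that $\nu_n\geq-\eta$ on $[-\Lambda,1]$. Let $\bar k$ be the supremum of $\kappa+\rho y\nu_n(y)$ over all $n$ and $y\in[0,1]$. By Eq. (\ref{koebe}) we have $\bar k\leq1$ and $\kappa-\rho\eta>0$. By Eq. (\ref{pconst}), $kp-\nu_n\leq\bar k/(1-x)+\eta$. Hence
\begin{equation}\label{upper}
\N(\mu,\nu_n,\nu_{n+1})\leq\frac{\bar k\Lambda}{1+\Lambda z}+\Lambda\eta.
\end{equation}
This applies to every $\nu_n$, so
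\begin{equation}\label{kbar}
\bar k\leq\kappa+\rho\Lambda\Big(\frac{\bar k}{1+\Lambda}+\eta\Big).
\end{equation}
In particular $\bar k\leq\kappa+\delta+0.3\eta$, where $\delta:=\kappa\rho/(3-\rho)\leq0.1$.

On the other hand, by Eq. (\ref{pa}) and Eq. (\ref{upper}),
\begin{equation}\label{lower}
\frac1\mu\,\N(\mu,\nu_n,\nu_{n+1})(1)\geq(\kappa-\rho\eta)\Big(\frac1{1+\Lambda}-\frac\eta2\Big)-\frac{\bar k\Lambda}{1-\Lambda^2}-\Lambda\eta.
\end{equation}
Taking $\mu=\mu_n$ and using $\Lambda\leq1/2$ we get
$$\eta\leq\tfrac23\big(\Lambda(\kappa+\delta)-\kappa(1-\Lambda)\big)^++\big(\tfrac\kappa4+\tfrac\rho3+0.1+0.25\big)\eta.$$
The last coefficient is smaller than $0.65$, so $\eta\leq\delta$. Then $\bar k+1.5\eta\leq\kappa+2.8\delta\leq1$, and Eq. (\ref{upper}) gives the first claim.

If $\Lambda\leq(3-\rho)/(6-\rho)$, the positive part above vanishes. Then $\eta=0$ and the right side of Eq. (\ref{lower}) is non-negative. The function $\N(\mu,\nu_n,\nu_{n+1})$ is non-increasing, since it is the nonlinearity of a composition of maps with non-negative Schwarzian derivative. So it is non-negative. Finally, Eq. (\ref{kbar}) with $\rho\geq1/6$ and $\Lambda\leq0.466$ gives $\bar k\leq0.88$.
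\end{proof}

\begin{prop}\label{fine}
For every tower, $\Lambda=\sup\mu_n$ satisfies
\begin{equation}\label{apriori}
d\Lambda^\gamma\leq1+0.7\Lambda^2.
\end{equation}
Furthermore Eq. (\ref{apriori}) and $\Lambda\leq1/2$ imply $\Lambda<0.435$ and $\rho\Lambda<0.08$.
\end{prop}
\begin{proof}
Suppose that $-\eta\leq\nu_n\leq a\Lambda/(1+\Lambda z)$ for all $n$, with $a\leq1$. Write $Y_n=e^{-\rho L_n}$, where $L_n=\int_{-\mu_n}^{\mu_n\mu_{n+2}}p_n$. Let $\bar p$ be the upper bound in Eq. (\ref{pa}). Then
$$L_n\leq\bar L_a:=\int_{-\Lambda}^{\Lambda^2}\bar p=\log\frac1{1-\Lambda}+\frac a2\log\frac{1+\Lambda^3}{1-\Lambda^2}<0.9.$$
Since $(1+\mu)\bar p(-\mu)\geq1$, the function $(1+\mu)^{-1}\int_{-\mu}^{\Lambda^2}\bar p$ increases with $\mu$. So $L_n/(1+\mu_n)\leq\bar L_a/(1+\Lambda)$. By Eq. (\ref{closing}) and Eq. (\ref{pa}),
$$\lambda_{n+2}^d\leq e^{3\eta/4}\frac{\rho L_n}{1+\mu_{n+1}}.$$
Multiply this by the same inequality for $n+1$, and let $\mu_{n+2}\to\Lambda$. We obtain
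\begin{equation}\label{A}
d\Lambda^\gamma\leq e^{3\eta/4}\frac{\bar L_a}{\Lambda+\Lambda^2}.
\end{equation}
Note that for $A<2$ the function $(A/d)^{1/\gamma}$ increases with $d$.

First take $a=1$ and $\eta=0.1$. The function $\bar L_1/\Lambda$ is convex in $\Lambda$, so it is at most $1.2(1+\Lambda)$, as one checks at $0$ and at $1/2$. Hence $d\Lambda^\gamma\leq1.3$. This gives $\Lambda\leq0.466$, and $\Lambda\leq0.19$ when $d\leq3$. So the second part of Lemma \ref{shape} applies, and we can take $a=0.88$ and $\eta=0$. For $\Lambda\leq0.466$,
$$\bar L_{0.88}\leq\Lambda+0.94\Lambda^2+0.78\Lambda^3+0.47\Lambda^4+\frac{0.32\Lambda^5}{1-\Lambda}\leq(\Lambda+\Lambda^2)(1+0.7\Lambda^2).$$
Now Eq. (\ref{A}) gives Eq. (\ref{apriori}).

By the monotonicity in $d$ noted above, Eq. (\ref{apriori}) implies $6\Lambda^2\leq1+0.7\Lambda^2$, so $\Lambda<0.435$. If $\Lambda\geq0.08d$, then $d\Lambda^\gamma\geq(0.08d)^{d/2}/0.08\geq e^{-1/(0.16e)}/0.08>1.25$, which contradicts Eq. (\ref{apriori}).
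\end{proof}

Let $\Lambda_0$ be the supremum of $\mu_0$ over all towers of order $d$. It also satisfies Eq. (\ref{apriori}). For the rest of the article, let $\hat\Lambda$ be the smallest of the numbers $0.34$, $0.40$, $0.435$ which is larger than $\Lambda_0$, and fix
$$\Lambda\in(\Lambda_0,\hat\Lambda]\quad\text{with}\quad\rho\Lambda\leq0.08.$$
Later we will take $\Lambda$ close to $\Lambda_0$.

A function $\nu\in C^2[-\Lambda,1]$ is called {\bf admissible} if
\begin{itemize}
\item[A1.] $\nu$ is non-increasing and $0\leq\nu\leq0.88\Lambda/(1+\Lambda z)$;
\item[A2.] $|(z\nu)''|\leq2.7\hat\Lambda\Lambda$ on $[0,1]$, and $|(z\nu)''|\leq4\hat\Lambda\Lambda$ on $[-\Lambda,0]$.
\end{itemize}
The admissible functions form a convex set. Under A1 the function $w$ is convex, and Eq. (\ref{pa}) gives
\begin{equation}\label{table}
\begin{array}{llll}
0\leq p'\leq p^2,&\multicolumn{2}{l}{0\leq p-1/(1-z)\leq0.24}&\text{on }[-\Lambda,1),\\
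\nu\leq0.473,&p\leq1.2,&(1-z)p\leq1.34&\text{on }[-\Lambda,0],\\
\nu\leq0.383,&p\leq1.42,&(1-z)p\leq1.2&\text{on }[0,\Lambda^2].
\end{array}
\end{equation}

Suppose that $\nu$ and $\nu^\circ$ satisfy A1, and that $s=(z\nu^\circ)'$ satisfies $|s'|\leq1.2E$ on $[0,1]$, for some $E\geq\Lambda$. Since $s(0)\geq0$ and $s\leq\nu^\circ$ on $[0,1]$, we also have $|s|\leq1.2E$ there. The function $k$ in Eq. (\ref{N}) has
$$k'=-\rho^2ys(y)p,\qquad k''=-\rho^2ys(y)p'+\rho^3y\big(s(y)+ys'(y)\big)p^2.$$
Therefore
\begin{equation}\label{k}
\kappa\leq k\leq0.88,\qquad|k'|\leq1.71\rho^2E,\qquad|k''|\leq4.85\rho^2E.
\end{equation}
If $\nu^\circ$ is admissible we can take $E=\Lambda$.

\begin{lem}\label{adm}
For every tower and every $\mu\in(0,\Lambda]$, the function $\N(\mu,\nu_n,\nu_{n+1})$ is admissible. In particular every $\nu_n$ is admissible.
\end{lem}
\begin{proof}
Property A1 follows from Lemma \ref{shape}. Let $E_+$ and $E_-$ be the suprema of $|(z\N)''|$ on $[0,1]$ and on $[-\Lambda,0]$, over all these functions. They are finite by compactness. Put $E=\max\{\Lambda,E_+/1.2,E_-/1.75\}$. By Eq. (\ref{N}),
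$$(z\N)''=-\mu^2\big(k\,(xp)''+2k'(xp)'+k''xp-(x\nu)''\big).$$
By Eq. (\ref{table}) we have $|(xp)'|\leq1.81$ and $|xp|\leq0.53$. Since $\rho\mu\leq0.08$, Eq. (\ref{k}) shows that the two middle terms contribute at most $0.06E$. Using Eq. (\ref{p2}) for the first term,
$$E_+\leq1.76\Lambda^2+0.06E+\Lambda^2E_-,\qquad E_-\leq3.31\Lambda^2+0.06E+\Lambda^2E_+.$$
So $E_+\leq1.16E$ and $E_-\leq1.73E$, which forces $E=\Lambda$. Solving the two inequalities we get
$$E_+\leq2.475\Lambda^2+0.0741\Lambda,\qquad E_-\leq3.779\Lambda^2+0.0741\Lambda.$$
This gives A2, because $\hat\Lambda\geq0.34$.
\end{proof}

\section{Contraction}

Consider two towers $(\lambda_n,w_n)$ and $(\tilde\lambda_n,\tilde w_n)$ of order $d$. Denote
$$t_n:=\log(\tilde\lambda_n/\lambda_n),\qquad\tau_n:=t_n+t_{n+1}=\log(\tilde\mu_n/\mu_n).$$
We always pass from the first tower to the second in two stages. In the first stage the numbers $\log\mu_j$ move linearly and the functions $\nu_j$ stay fixed. In the second stage the functions $\nu_j$ move linearly to $\tilde\nu_j$, so they remain admissible.

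We say that $v\in C^1[-\Lambda,1]$ has {\bf size} at most $(B_0,B_+,B_-)$ if
$$|v(0)|\leq B_0,\qquad|v'|\leq B_+\text{ on }[0,1],\qquad|v'|\leq B_-\text{ on }[-\Lambda,0].$$

\subsection{Variation of the nonlinearity}
Let $\bar\nu_{n+2}$ be the average of $\N(\mu,\nu_n,\nu_{n+1})$ along the first stage. It is admissible. Define the {\bf remainder} $r_{n+2}$ by
\begin{equation}\label{split}
\tilde\nu_{n+2}-\nu_{n+2}=\tau_n\,(z\bar\nu_{n+2})'+r_{n+2}.
\end{equation}
Note that $(z\bar\nu_{n+2})'$ has size at most $\Lambda\cdot(0.88,\,2.7\hat\Lambda,\,4\hat\Lambda)$.

\begin{lem}\label{var1}
Let $B_+\leq B_-$ and $0.67B_0+0.28B_++0.12B_-\leq1.1$. Suppose that $|\tau_n|\leq D$, and that $\tilde\nu_n-\nu_n$ and $\tilde\nu_{n+1}-\nu_{n+1}$ have size at most $D\cdot(B_0,B_+,B_-)$. Then $r_{n+2}$ has size at most $D\cdot(B_0',B_+',B_-')$, where
\begin{align*}
B_0'&=(\hat\Lambda/2+0.136)B_0+0.173B_++0.03\Lambda,\\
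B_+'&=0.1B_0+0.07B_++1.5\hat\Lambda^2B_-+0.07\Lambda,\\
B_-'&=0.12B_0+(1.4\hat\Lambda^2+0.1)B_++0.07\Lambda.
\end{align*}
\end{lem}
\begin{proof}
All the estimates are linear in $D$, so we write them for $D=1$. The derivative of $\N$ with respect to $\log\mu$ is $(z\N)'+\mu k'(x)\,\mu p(-\mu)$. Its derivative in the direction $(v,v^\circ)$ of $(\nu,\nu^\circ)$ is
\begin{equation}\label{three}
\mu\,(k\dot p-v)(x)+\mu\rho\,p(x)\,y\,v^\circ(y)+\mu k'(x)\int_{-\mu}^x\dot p.
\end{equation}
So we have to estimate Eq. (\ref{three}) and the term $\mu k'(x)\,\mu p(-\mu)$.

We begin with $\dot p$. Let $\omega$ be the value of Eq. (\ref{pdot}) for $v=1$. By convexity,
\begin{equation}\label{convex}
\big(1-p(x)(t-x)\big)^+\leq\frac{w(t)}{w(x)}\leq\frac{1-t}{1-x}\qquad\text{for }x\leq t\leq1.
\end{equation}
Hence $1/2\leq\omega\leq(1-x)p/2$. Together with Eq. (\ref{table}), Eq. (\ref{convex}) also gives
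$$|\dot p(0)-\omega(0)v(0)|\leq0.2B_+,$$
and $|\dot p|\leq0.67B_0+0.28B_++0.12B_-\leq1.1$ on $[-\Lambda,\Lambda^2]$. Next,
$$\dot p'=(2p-\nu)\dot p-pv=\big((2p-\nu)\omega-p\big)v+(2p-\nu)(\dot p-\omega v).$$
By Eq. (\ref{pconst}), $(1-x)(2p-\nu)\leq2+(1-x)^2\nu^2/6\leq2.08$. So the coefficient of $v$ lies in $[-\nu/2,0.04p]$. Moreover $|\dot p-\omega v|\leq\frac16(1-x)^2p\sup_{[x,1]}|v'|$. We obtain
\begin{align*}
|\dot p'|&\leq0.237(B_0+\Lambda B_-)+0.465B_-&&\text{on }[-\Lambda,0],\\
|\dot p'|&\leq0.192(B_0+\Lambda^2B_+)+0.416B_+&&\text{on }[0,\Lambda^2].
\end{align*}

Now we collect the terms. Recall that $z\geq0$ corresponds to $x\leq0$, and that $d/dz=-\mu\,d/dx$.

{\it First term.} We have $0\leq1-k(0)\omega(0)\leq(1+\rho)/2$. Leave aside the term $\mu^2k'\dot p$ of its derivative. Then its size is at most
$$\Big((\hat\Lambda/2+0.04)B_0+0.077B_+,\ \ 0.04B_0+1.5\hat\Lambda^2B_-,\ \ 0.033B_0+1.4\hat\Lambda^2B_+\Big).$$

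{\it Second term.} At $z=0$ it is at most $0.096(B_0+B_+)$. Its derivative is bounded by
$$p^2\big(\mu^2\rho(B_0+B_+)+\mu^2\rho^2(B_0+2B_+)\big).$$
This is at most $0.06B_0+0.07B_+$ for $z\geq0$, and $0.084B_0+0.1B_+$ for $z\leq0$.

{\it Terms with $k'$ or $k''$.} By Eq. (\ref{k}), their total contribution at $z=0$ is at most $1.71(\rho\Lambda)^2(1.1+1.2)\Lambda\leq0.03\Lambda$. Their total contribution to the derivative is at most
$$(\rho\Lambda)^2\Big(4.85\Lambda\big(1.1(1+\Lambda)+1.2\big)+2\cdot1.71\cdot1.1\Big)\Lambda\leq0.07\Lambda.$$
Adding up, we get the Lemma.
\end{proof}

\subsection{Variation of the scaling factors}

\begin{lem}\label{var2}
Suppose that $2|t_j|\leq D$ for $n-2\leq j\leq n+3$, and that $r_n$ and $r_{n+1}$ have size at most $D\Lambda\cdot(R_0,R_+,R_-)$. Then $d\,|t_{n+2}|\leq(1+g\Lambda)D$, provided that
\begin{equation}\label{g}
g\geq1.76+(1.09+0.75\hat\Lambda)R_0+0.6R_++0.05R_-.
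\end{equation}
\end{lem}
\begin{proof}
Write $\mu,\mu^\circ,\mu'$ for $\mu_n,\mu_{n+1},\mu_{n+2}$, and $p,p^\circ$ for $p_n,p_{n+1}$. Eq. (\ref{closing}) reads
$$d\log\lambda_{n+2}=-\int_{-\mu^\circ}^Yp^\circ,\qquad Y=e^{-\rho L},\qquad L=\int_{-\mu}^{\mu\mu'}p.$$
The derivative of the right side with respect to $L$ is $\vartheta=\rho Yp^\circ(Y)$. By Eq. (\ref{table}),
$$\vartheta L\leq\frac{\rho L}{e^{\rho L}-1}(1+0.24\rho L)\leq1.$$

{\it First stage.} The variation is $e_1\tau_n+e_2\tau_{n+2}-e_3\tau_{n+1}$, where $e_1,e_2,e_3$ are the averages of
$$\vartheta\big(\mu p(-\mu)+\mu\mu'p(\mu\mu')\big),\qquad\vartheta\mu\mu'p(\mu\mu'),\qquad\mu^\circ p^\circ(-\mu^\circ).$$
We claim that
\begin{equation}\label{e}
0\leq e_1\leq1,\qquad0\leq e_2\leq\Lambda,\qquad0\leq e_3\leq1/2.
\end{equation}
The last bound follows from Eq. (\ref{table}). For the first one, it is enough to show that $\int_{-\mu}^{\mu\mu'}xp'\leq0$. By Eq. (\ref{p1}) and the convexity of $(1-x)^{-2}$,
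\begin{align*}
\int_{-\mu}^0|x|p'&\geq\frac{\mu^2}2\big((1+2\Lambda/3)^{-2}-0.33\big)\geq0.135\mu^2,\\
\int_0^{\mu\mu'}xp'&\leq\frac{\mu^2\Lambda^2}{6}\big(1+2(1-\Lambda^2)^{-2}\big)\leq0.128\mu^2.
\end{align*}
For the second one, note that $(1-x)p$ is non-increasing, by Eq. (\ref{pconst}). Hence
$$\frac{\mu\mu'p(\mu\mu')}{L}\leq\frac{\mu\mu'}{(1-\mu\mu')\log\frac{1+\mu}{1-\mu\mu'}}\leq\frac{\mu'(2+\mu-\mu\mu')}{2(1+\mu')(1-\mu\mu')}\leq\frac{\Lambda(2-\Lambda)}{2(1-\Lambda^2)}\leq\Lambda.$$

{\it Second stage.} The variation is the average of $F(\tilde\nu_n-\nu_n)-F^\circ(\tilde\nu_{n+1}-\nu_{n+1})$, where, by Eq. (\ref{pdot}),
$$F(v):=\vartheta\int_{-\mu}^{\mu\mu'}\dot p,\qquad F^\circ(v):=\int_{-\mu^\circ}^1vH,\qquad H(t):=\frac{w^\circ(t)}{w^\circ(\min\{t,Y\})}-\frac{w^\circ(t)}{w^\circ(-\mu^\circ)}.$$
Since $\vartheta L\leq1$, the number $|F(v)|$ is at most the mean of $|\dot p|/p$ with respect to the increasing weight $p$. We treat the two summands of Eq. (\ref{split}) separately.

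Let $v=h'$, where $h=z\bar\nu$ and $\bar\nu$ is admissible. Integrating by parts, $\dot p(x)/p(x)$ is the mean of $h(t)-h(x)$ over $t\in[x,1]$, with respect to the non-increasing weight $|w'|$. For $x\in[0,\Lambda^2]$ its absolute value is at most $0.44(1+x)\Lambda\leq0.53\Lambda$. For $x\leq0$ we have $0\leq h(t)-h(x)\leq\Lambda(0.88t^++1.09|x|)$. So its absolute value is at most
$$\Lambda\Big(\frac{0.44}{1+|x|}+1.09|x|\Big).$$
This increases with $|x|$, and its mean on $[-0.435,0]$ is less than $0.61\Lambda$. Therefore
\begin{equation}\label{a}
|F(h')|\leq0.61\Lambda.
\end{equation}
Integrating by parts again, $F^\circ(h')$ is a mean of differences $h(t')-h(t)$ with $-\mu^\circ\leq t\leq Y\leq t'\leq1$, multiplied by $1-w^\circ(Y)/w^\circ(-\mu^\circ)$. These differences are at most $1/2$, by A1. They are non-negative if $t\leq0$. By A2 we have $|\bar\nu'|\leq0.6\Lambda$ on $[0,1]$, so for $t\geq0$ they are at least $-0.6\Lambda t(1-t)$. Therefore
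\begin{equation}\label{b}
-0.15\Lambda\leq F^\circ(h')\leq1/2.
\end{equation}

Now let $v$ have size at most $(R_0,R_+,R_-)$. By Eq. (\ref{convex}),
$$\frac{|\dot p|}{p}\leq\frac{1-x}2R_0+\frac3{16}R_++\frac{(x^-)^2}2R_-,$$
so
$$|F(v)|\leq(1/2+\Lambda/4)R_0+0.19R_++0.032R_-.$$
By Eq. (\ref{table}),
$$0\leq H(t)\leq1-\frac{1-t}{1+\Lambda}\big(1-0.24(t+\Lambda)\big),$$
and $H(t)\leq1.2(t+\Lambda)$ for $t\leq0$. So
$$|F^\circ(v)|\leq(0.59+\Lambda/2)R_0+0.41R_++0.017R_-.$$

{\it Conclusion.} We have found numbers $a$ and $b$, satisfying the bounds in Eq. (\ref{a}) and Eq. (\ref{b}) respectively, such that
\begin{align*}
d\,t_{n+2}={}&a\,t_{n-2}+(a-b)t_{n-1}+(e_1-b)t_n+(e_1-e_3)t_{n+1}\\
&+(e_2-e_3)t_{n+2}+e_2t_{n+3}+\mathcal{R},
\end{align*}
with $|\mathcal{R}|\leq(g-1.76)\Lambda D$. By Eq. (\ref{e}) and Eq. (\ref{b}),
$$|b|+|e_1-b|\leq1+0.3\Lambda,\qquad|e_1-e_3|+|e_2-e_3|\leq1+\Lambda.$$
So the absolute values of the six coefficients add up to at most $2+3.52\Lambda$.
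\end{proof}

\subsection{Convergence of renormalization}
We choose the constants according to the following table.
$$\begin{array}{c|cccc}
\hat\Lambda&R_0&R_+&R_-&g\\\hline
0.34&0.85&0.74&0.72&3.39\\
0.40&1.05&1.04&1.00&3.90\\
0.435&1.20&1.31&1.24&4.31
\end{array}$$
In each row Eq. (\ref{g}) holds. Moreover the numbers
\begin{equation}\label{B}
(B_0,B_+,B_-):=\Lambda\cdot(0.88+R_0,\ 2.7\hat\Lambda+R_+,\ 4\hat\Lambda+R_-)
\end{equation}
satisfy the assumptions of Lemma \ref{var1}, and
\begin{equation}\label{strict}
B_0'<\Lambda R_0,\qquad B_+'<\Lambda R_+,\qquad B_-'<\Lambda R_-.
\end{equation}
Indeed, in the three rows $(B_0',B_+',B_-')/\Lambda$ is at most
$$(0.847,\,0.720,\,0.712),\qquad(1.046,\,1.036,\,0.989),\qquad(1.196,\,1.298,\,1.227).$$

\begin{lem}\label{gap}
We have $g\Lambda_0<\gamma$.
\end{lem}
\begin{proof}
Suppose that $\gamma\leq g\Lambda_0$. The function $s\mapsto(2+2s)\Lambda_0^s$ is log-concave and equals $2$ at $s=0$. By Eq. (\ref{apriori}) it is at most $1+0.7\Lambda_0^2<2$ at $s=\gamma$. So the same bound holds at $s=g\Lambda_0$, that is,
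\begin{equation}\label{absurd}
\frac{2+2g\Lambda_0}{1+0.7\Lambda_0^2}\,\Lambda_0^{g\Lambda_0}\leq1.
\end{equation}
The first factor increases with $\Lambda_0$, and the second is at least $e^{-g/e}$. So on the intervals $[0.25,0.34)$, $[0.34,0.40)$ and $[0.40,0.435)$ the left side exceeds $1.01$, $1.02$ and $1.003$ respectively.

For $\Lambda_0\leq0.25$ we have $g=3.39$ and $\log(1+g\Lambda_0)\geq2.45\Lambda_0$. The minimum of $2.45s+3.39s\log s$ is larger than $-0.61$. So the left side exceeds $2e^{-0.61}/1.044>1$. In every case Eq. (\ref{absurd}) fails.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{univ}}]
Take $\Lambda$ so close to $\Lambda_0$ that $g\Lambda<\gamma$, that is, $2(1+g\Lambda)<d$. Given two towers, let $D_n$ be the smallest number such that $2|t_n|\leq D_n$ and $r_n$ has size at most $D_n\Lambda\cdot(R_0,R_+,R_-)$. The sequence $D_n$ is bounded. By Eq. (\ref{split}), $\tilde\nu_n-\nu_n$ has size at most $\max\{D_{n-2},D_{n-1},D_n\}$ times the triple in Eq. (\ref{B}). So Lemma \ref{var1}, Eq. (\ref{strict}) and Lemma \ref{var2} give $\theta<1$ such that
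\begin{equation}\label{max}
D_n\leq\theta\max_{|j-n|\leq4}D_j.
\end{equation}
Hence $D_n=0$ for all $n$, and the two towers coincide. A tower exists by Lemma \ref{limit}. Its shift is also a tower, so it is a constant sequence $(\lambda^\star,w^\star)$.

Now compare this tower with the sequence $(\tilde\lambda_n,\tilde w_n)$ of a map $f\in\F_d$. By Lemma \ref{limit} and uniqueness, this sequence converges to $(\lambda^\star,w^\star)$, and $\tilde w_n$ converges with all its derivatives. The identities in the proofs of Lemmas \ref{var1} and \ref{var2} use only Eq. (\ref{rec}) and Eq. (\ref{closing}), so they remain exact. For large $n$ we have $\tilde\mu_n\leq\Lambda$, and the coefficients and kernels in those identities converge to the ones of the tower. So Eq. (\ref{max}) holds for all large $n$, with a slightly larger $\theta<1$. Since $D_n$ is bounded, iteration gives $D_n\leq C\theta^{n/4}$. Thus $\tilde\lambda_n\to\lambda^\star$, and $\tilde w_n\to w^\star$ on $[-\Lambda,1]$, exponentially fast. By Proposition \ref{known}.iv and the two-constants theorem, the convergence is exponential on every compact subset of $\mathbb{C}_{(\lambda^\star)^2}$.

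It remains to study the dependence on $d$. Since $(\lambda^\star)^{d}\asymp(\lambda^\star)^2$, the number $\lambda^\star$ is locally bounded away from zero. By compactness and uniqueness, $(\lambda^\star,w^\star)$ is continuous in $d$.

Fix $d$, and let $\Delta$ be the disc with diameter $(-\Lambda,1+\epsilon)$. For the tower we have $y(1)=1$ and $0<y'(1)<1$. So for small $\epsilon>0$ the maps $z\mapsto-(\lambda^\star)^2z$ and $y$ send this diameter compactly into itself. By the Schwarz lemma they send $\Delta$ compactly into itself. Therefore the right sides of Eq. (\ref{rec}) and Eq. (\ref{closing}), evaluated on constant sequences, define an analytic map
$$(\lambda,w)\mapsto\mathcal{T}_d(\lambda,w)$$
near its fixed point $(\lambda^\star,w^\star)$. Here $w$ runs over the bounded holomorphic functions on $\Delta$ with $w(0)=1$ and $w(1)=0$. This map is analytic in $d$ and its derivative is compact. The proofs of Lemmas \ref{var1} and \ref{var2} estimate derivatives, so Eq. (\ref{max}) also applies to real infinitesimal variations. Hence $1$ is not an eigenvalue of the derivative, and the Implicit Function Theorem completes the proof.
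\end{proof}

\section{Applications to wild attractors}

We recall the induced map of \cite{bkns} and \cite[Section 8.2]{ms}. For $f\in\F_d$ one takes points $u_n$, between $0$ and $c_n$, such that $f_n(u_{n+1})=u_n$. The induced map is equal to $f_n$ on the {\bf state} $\{|u_{n+1}|<|x|<|u_n|\}$. It sends each component of this state onto the interval between $u_n$ and $u_{n-2}$. After identifying $x$ with $-x$ and rescaling the states, it becomes a deterministic random walk.

For the constant tower, let $G(z):=(w^\star(z)/w^\star(-\lambda^2))^\rho$, where $\lambda=\lambda^\star$. This map has non-negative Schwarzian derivative, and $G^2$ sends $[0,1]$ into $(0,1)$. So $G^2$ contracts the hyperbolic metric of $(0,1)$ uniformly, and $G$ has a unique fixed point $\sigma\in(0,1)$, which is attracting. Taking $u_n=\sigma c_n$ we get a homogeneous random walk. Its base is the Markov map of $[\lambda,1]$ whose inverse branches are
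\begin{equation}\label{branches}
\xi\mapsto\frac\lambda\sigma G(\sigma\lambda^j\xi)\quad(j\geq0),\qquad\xi\mapsto\frac\lambda\sigma G(-\sigma\lambda^j\xi)\quad(j\geq-2).
\end{equation}
On these branches the drift is $j$. Define $M(d)$ as the mean drift, with respect to the absolutely continuous invariant probability of the base.

\begin{prop}[Moreira and Smania \cite{ms}]\label{msprop}
Suppose that for every $f\in\F_d$ the ratios $|u_{n+1}/u_n|$ and the rescaled branches of the induced map converge exponentially fast, with all derivatives, to those of the constant tower. Then the three implications of Theorem \ref{metric} hold for this $d$.
\end{prop}

This is what the proofs of Theorems 9 and 11 of \cite{ms} establish. Under this hypothesis the random walk of $f$ is an asymptotically small perturbation of the homogeneous one, and the stability theorems of \cite{ms} apply. The parity of $d$ is used there only to obtain the hypothesis from \cite{sm}.

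\begin{proof}[{\bf Proof of Theorem \ref{metric}}]
For $f\in\F_d$, the numbers $\sigma_n=u_n/c_n\in(0,1)$ satisfy
$$\sigma_{n+1}=G_n(\sigma_n),\qquad G_n:=\big(w_n/w_n(-\mu_n)\big)^\rho.$$
By Theorem \ref{univ}, $G_n\to G$ exponentially fast. Since $G^2$ is a uniform contraction, $\sigma_n\to\sigma$ exponentially fast too. The inverse branches of the induced map are rescalings of the maps $G_n$, restricted to intervals which converge to $[-\sigma\lambda^{-2},\sigma]$. This interval is compactly contained in $(-\lambda^{-2},1)$. So the hypothesis of Proposition \ref{msprop} holds.

By Theorem \ref{univ}, $\lambda$, $G$ and $\sigma$ depend analytically on $d$. The only branches in Eq. (\ref{branches}) whose images reach the endpoints of $[\lambda,1]$ are the first one with $j=0$ and the second one with $j=-2$. They do so at $\xi=1$. Since $G(-z/\lambda^2)=G^2(z)/\lambda$, their derivatives there, in the coordinate $\log\xi$, are $G'(\sigma)$ and $G'(\sigma)^2$. So all the branches send a slightly larger interval compactly into itself. By the Schwarz lemma, the same holds for the disc with that diameter.

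On this disc the derivatives of the branches are $O(|\lambda|^j)$, also for nearby complex values of $d$. Hence the transfer operator, acting on the bounded holomorphic functions on the disc, is compact and analytic in $d$. Its eigenvalue $1$ is simple, so the invariant density is analytic in $d$. The series which defines the mean drift converges exponentially fast, so $M$ is analytic.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{critical}}]
Dudko and Gaidashev \cite{dg} prove that the Fibonacci renormalization has a real analytic cycle of order $3.8$ without a wild attractor, and one of order $5.1$ with a wild attractor. For a cycle, item iii. of Proposition \ref{known} is automatic and the sequence $(\lambda_n,w_n)$ is periodic. So it is a tower, and by Theorem \ref{univ} it is the constant one. Hence
$$M(3.8)\leq0<M(5.1).$$
Let $d_\ast$ be the largest zero of $M$ in $[3.8,5.1)$. Then $M>0$ on $(d_\ast,5.1]$, and Theorem \ref{metric} gives both assertions.
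\end{proof}

\end{document}
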